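\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\li}{\ell_\infty}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\im}{\mathrm{im}\,}

\begin{document}
\title{$G$-Instantons on Kleinian Singularities and Vertex Operator Algebras for Pairs of Dynkin Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply-laced simple group and let $\Gamma$ be a nontrivial finite subgroup of $SL(2,\C)$. We construct geometric realizations of two vertex operator algebras on the intersection cohomology of Uhlenbeck spaces of $G$-instantons, one using $\C^2/\Gamma$ and one using its minimal resolution. The two algebras are mutual commutants in a lattice vertex algebra, and they trade places when $G$ and $\Gamma$ are exchanged by the McKay correspondence. This gives a level-rank duality for every pair of ADE diagrams. For binary dihedral $\Gamma$ we obtain integrable representations of the affinization of the Chevalley fixed subalgebra of $\mathrm{Lie}(G)$.
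\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected group of type ADE, with maximal torus $T$ and root lattice $Q$. Let $\Gamma\subset SL(2,\C)$ be a nontrivial finite subgroup, let $X$ be the minimal resolution of $S=\C^2/\Gamma$, and let $Q'$ be the root lattice attached to $\Gamma$ by the McKay correspondence. Denote the ranks of $Q,Q'$ by $r,r'$ and their Coxeter numbers by $h,h'$.

For $Y=X$ or $S$, let $U(Y;\mu,n)$ be the Uhlenbeck space of framed $G$-instantons on $Y$ with instanton number $n$ and holonomy $\mu:\Gamma\to T$ at infinity. On $S$ we take instantons with trivial holonomy at the singular point. The torus $T$ acts by changing the framing, and we let $\HH(Y;\mu,n)$ be the hyperbolic stalk of the intersection cohomology sheaf. This space has a basis of Lagrangian cycles, the analogues of Mirkovi\'c--Vilonen cycles. For $Y=S$ it determines the dimension of the total intersection cohomology (Corollary \ref{total}). Restriction of cycles gives a surjection $\HH(X;\mu,n)\to\HH(S;\mu,n)$.

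Let $V$ be the vertex operator algebra of the lattice $Q\otimes Q'$. Each $\mu$ determines an irreducible $V$-module $V_\mu$. The conformal vector $\omega$ of $V$ is the sum of two commuting Virasoro vectors
\begin{equation}\label{omega}
\omega^G=\frac{1}{h+h'}\Big(h\,\omega+\sum_x e^x\Big),\qquad
\omega^\Gamma=\frac{1}{h+h'}\Big(h'\omega-\sum_x e^x\Big),
\end{equation}
where $x$ runs over the vectors $\alpha\otimes\beta$ with $\alpha,\beta$ roots. Write $L_0^G,L_0^\Gamma$ for their zero modes, and let $\V(G,\Gamma)\subset V$ be the kernel of $L_0^\Gamma$. This is a unitary vertex operator algebra of central charge $rr'h/(h+h')$. Our main result is the following.

\begin{theorem}\label{main}
There is an isomorphism $\bigoplus_n\HH(X;\mu,n)\simeq V_\mu$, taking $n$ to $L_0$, with the following properties.

(i) The middle intersection cohomology $\bigoplus_n IH_c^{mid}(U(X;\mu,n))$ is the eigenspace of $L_0^G$ for the eigenvalue $a(\mu)$ of Section 2.2, which is $0$ for trivial $\mu$.

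(ii) The restriction map to $\bigoplus_n\HH(S;\mu,n)$ has kernel $\im L_0^\Gamma$. Hence $\bigoplus_n\HH(S;\mu,n)$ is a geometric realization of the $\V(G,\Gamma)$-module $\ker L_0^\Gamma\subset V_\mu$.
\end{theorem}

The isomorphism is characterized geometrically in Proposition \ref{adapted}, up to rescaling the degree $n$ part by $c\kappa^n$. Up to an automorphism of signs, formula (\ref{omega}) is symmetric in $G$ and $\Gamma$. This gives a duality.

\begin{theorem}\label{duality}
For $i=1,2$ let $G_i$ correspond to $\Gamma_i$ under the McKay correspondence, and take trivial holonomy at infinity. Then
\[
\bigoplus_n\HH_{G_1}(\C^2/\Gamma_2;n)\ \simeq\ \V(G_1,\Gamma_2)\ \simeq\ \bigoplus_n IH_c^{mid}\big(U_{G_2}(\widetilde{\C^2/\Gamma_1};n)\big).
\]
Moreover, the middle intersection cohomologies for $G_1$-instantons on $\widetilde{\C^2/\Gamma_2}$ and for $G_2$-instantons on $\widetilde{\C^2/\Gamma_1}$ are mutual commutants in one lattice vertex operator algebra.
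\end{theorem}

For $\Gamma=\Z_k$, the algebra $\V(G,\Gamma)$ is the parafermion algebra of $\widehat\g$ at level $k$. For binary dihedral $\Gamma$ a different affine Lie algebra appears. Let $\mathfrak k\subset\g=\mathrm{Lie}(G)$ be the fixed subalgebra of the Chevalley involution.

\begin{theorem}\label{dihedral}
Let $\Gamma$ be of type $D_k$, and let $\mu$ run over the homomorphisms $\Gamma\to\Gamma/\Z_{2k-4}\to T$. Then $\bigoplus_{\mu,n}\HH(S;\mu,n)$ is a vertex operator algebra which contains $\widehat{\mathfrak k}$, at level $k$ for the normalized form of $\g$, as a conformal subalgebra. If $G\neq SL(2)$, it is a finite direct sum of irreducible integrable $\widehat{\mathfrak k}$-modules.
\end{theorem}

For example, $E_8$-instantons on the $D_k$ singularity realize level $k$ representations of $\widehat{so(16)}$.

The subject begins with Nakajima's construction [Na94], [Na98] of level $m$ representations of the affine algebra of $\Gamma$ from $U(m)$-instantons. I.~Frenkel conjectured that $G$-instantons on $\widetilde{\C^2/\Z_k}$ give level $k$ representations of $\widehat\g$, and Licata [Li] studied this for unitary groups. Braverman and Finkelberg [BF] made the conjecture precise using intersection cohomology. In type A it is related to Nakajima's construction by level-rank duality [Fr], [Na09]. The case of trivial $\Gamma$ is treated in [BFG] and [BFN].

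Two questions are raised in [Li]. One asks which representations arise when neither $G$ nor $\Gamma$ is of type A. The other asks for a level-rank duality between the intersection cohomologies of Uhlenbeck spaces. Nakajima later remarked that not even a conjectural description was available when, say, both diagrams are $E_8$ [Na17]. Theorems \ref{main} and \ref{duality} answer both questions for the holonomies considered here.

The use of hyperbolic restriction, and of Levi subgroups of rank two to check relations, comes from [BFN], which builds on [MO]. The Virasoro vectors attached to single roots are those of [GKO] and [DLMN]. Vertex algebras of lattices such as $Q\otimes E_8$ and $A_2\otimes Q'$ were studied in [CL] and [LY], and classical level-rank dualities of vertex algebras in [JLi] and [JLa]. We prove part (i) by a codimension one argument in equivariant cohomology, of the kind used in [GR]. We prove part (ii) by reducing to $\Gamma=\Z_2$ and computing the trace of a Casimir operator and of its square. This is a second order version of the argument behind Freudenthal's formula.

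\section{Algebraic Preliminaries}

\subsection{The Lattice Vertex Algebra}

Let $\Delta,\Delta'$ be the root systems of $Q,Q'$, let $\h,\h'$ be their complex spans, and let $\g'$ be the Lie algebra of $\Delta'$. Choose integral bilinear forms $b,b'$ on $Q,Q'$ with $b+b^t=(\,,)$ and $b'+b'^t=(\,,)$. We define $V$ using the cocycle $(-1)^{(\,,)\otimes b'}$.

The group $\mathrm{Hom}(\Gamma,T)$ is $(Q\otimes Q'^*)/(Q\otimes Q')$, so we may regard $\mu$ as a coset and set
\[
V_\mu=\bigoplus_{\gamma\in\mu}\Sym\big(\h\otimes\h'\otimes t^{-1}\C[t^{-1}]\big)\,e^\gamma .
\]
These modules are unitary [DL]. For a subspace $U\subset\h\otimes\h'$, let $\omega_U$ be the conformal vector of its Heisenberg algebra.

The quadratic form $q(x)=(b^t\otimes b')(x,x)$ equals $1$ on each product of roots $\alpha\otimes\beta$. Modulo $2$, its polarization is $(\,,)\otimes b'+b\otimes(\,,)$. Therefore
\[
\sigma(e^x)=(-1)^{q(x)}e^x
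\]
defines an isomorphism from $V$ to the algebra built with the roles of $Q$ and $Q'$ reversed. It exchanges the two vectors in (\ref{omega}).

\subsection{A Commuting Pair of Virasoro Vectors}

For $\alpha\in\Delta$ and $\beta\in\Delta'$ set
\[
\omega^\alpha=\frac{1}{h'+2}\Big(2\omega_{\alpha\otimes\h'}+\sum_{\beta\in\Delta'}e^{\alpha\otimes\beta}\Big),\qquad
\omega^\beta=\frac{1}{h+2}\Big(2\omega_{\h\otimes\beta}-\sum_{\alpha\in\Delta}e^{\alpha\otimes\beta}\Big).
\]
Then
\begin{equation}\label{sums}
\omega^G=\frac{h'+2}{h+h'}\sum_{\alpha>0}\omega^\alpha,\qquad \omega^\Gamma=\frac{h+2}{h+h'}\sum_{\beta>0}\omega^\beta .
\end{equation}

If $Q=A_{m-1}$, then $V\subset V_{Q'}^{\otimes m}$, and the diagonal $\widehat{\g}'$ acts on this tensor power at level $m$. For $\alpha=\epsilon_a-\epsilon_b$ we have
\begin{equation}\label{gko}
\omega^\alpha=\frac{1}{h'+2}(\omega_a+\omega_b-\Omega_{ab}),
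\end{equation}
where $\Omega_{ab}$ is the Casimir tensor of $\g'$ in the factors $a,b$. This is the coset vector of [GKO], so it commutes with the diagonal $\widehat\g'$. In the same case, $\omega^\beta$ is the Sugawara vector of the diagonal subalgebra $\widehat{sl}_2^{\,\beta}$ minus its Heisenberg part. Using $\sigma$, the same statements hold with $G$ and $\Gamma$ reversed.

In particular all the zero modes $L_0^\alpha,L_0^\beta$ are positive semidefinite. Let $a_\alpha(\mu)$ be the lowest eigenvalue of $L_0^\alpha$ on $V_\mu$, and put $a(\mu)=\frac{h'+2}{h+h'}\sum_{\alpha>0}a_\alpha(\mu)$.

\begin{lemma}\label{commute}
(a) The fields of $\omega^\alpha$ and $\omega^\beta$ commute.

(b) On $V_\mu$ we have $\im L_0^\Gamma=\sum_j\im L_0^{\beta_j}$, where the $\beta_j$ are the simple roots of $\Delta'$.
\end{lemma}
\begin{proof}
(a) For $Q$ of type A this follows from the description above. The case $A_1$ shows that $2\omega_{\alpha\otimes\beta}-e^{\alpha\otimes\beta}-e^{-\alpha\otimes\beta}$ commutes with $\omega^\alpha$. So do $\omega_{\alpha^\perp\otimes\beta}$ and the $e^{\alpha_1\otimes\beta}$ with $\alpha_1\perp\alpha$. The remaining roots $\alpha_1$ fall into groups of four, one for each $A_2$ containing $\alpha$. By the case $A_2$, the sum of the $e^{\alpha_1\otimes\beta}$ over each group commutes with $\omega^\alpha$.

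(b) Taking orthogonal complements, we must show that a vector $v$ killed by the $L_0^{\beta_j}$ is killed by every $L_0^\beta$. By unitarity, $L_0^\beta v=0$ implies $L_i^\beta v=0$ for all $i\geq-1$. If $(\beta,\beta')=-1$, then (\ref{gko}) gives
\[
\omega^\beta_{(1)}\omega^{\beta'}=\tfrac{1}{h+2}\big(\omega^\beta+\omega^{\beta'}-\omega^{\beta+\beta'}\big).
\]
The zero mode of the left side is $[L_0^\beta,L_0^{\beta'}]-[L_{-1}^\beta,L_1^{\beta'}]$. The claim follows by induction on the height.
\end{proof}

Thus $\omega^G$ and $\omega^\Gamma$ commute and sum to $\omega$, so they are Virasoro vectors. Their central charges are $rr'h/(h+h')$ and $rr'h'/(h+h')$. By unitarity, $\ker L_0^\Gamma$ and $\ker L_0^G$ are the commutants of $\omega^\Gamma$ and $\omega^G$ in $V$. They are therefore each other's commutants.

\section{Geometry of Uhlenbeck Spaces}

\subsection{Construction of Uhlenbeck Spaces}

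Let $C_j\subset X$ be the exceptional curve with class $\beta_j\in H_2(X)=Q'$. Let $X_j$ be obtained from $X$ by contracting $C_j$ alone. From now on $Y$ is one of $S,X_j,X$, regarded as a smooth orbifold, and $\overline Y$ is its compactification by $\li=[\mathbb P^1/\Gamma]$.

A homomorphism $\mu:\Gamma\to G$ defines a $G$-bundle on $\li$. A framed bundle is a $G$-bundle $E$ on $\overline Y$ identified with this bundle along $\li$. If $\mathcal E$ is any associated vector bundle, then $\mathcal E(-\li)$ has no sections on the formal neighborhood of $\li$. Serre duality then gives $H^2(\mathcal E(-\li))=0$, and on $X$ it also gives $H^2(\mathcal E(-\li-C_j))=0$.

Let $\Bun(Y)$ be the smooth moduli space of framed bundles of instanton number $n$ with trivial holonomy at the orbifold points of $Y$. Pullback identifies $\Bun(X_j)$ with the set of bundles in $\Bun(X)$ which are trivial on $C_j$, and
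\begin{equation}\label{cap}
\Bun(S)=\bigcap_j\Bun(X_j).
\end{equation}
These open sets are dense, because restriction to $C_j$ is a smooth map and the generic $G$-bundle on $\mathbb P^1$ is trivial.

Fix a faithful representation $\rho:G\to SL(N)$. We recall the quiver description of rank $N$ bundles [Na07], [Na09, \S4]. There is an affine quiver variety for $Y=S$, and there are partial resolutions of it for $Y=X_j,X$, defined by stability parameters orthogonal to the imaginary root $\delta$. Their points are pairs $(\mathcal E,\Theta)$, where $\mathcal E$ is a framed vector bundle and $\Theta$ is a semisimple sheaf of finite length on $Y$. The monad, followed by the McKay equivalence [KV], identifies deformations of the polystable representation with framed deformations of the complex $\mathcal E\oplus\Theta[-1]$. A nearby generic parameter gives the smooth Gieseker space of framed torsion-free sheaves on $X$.

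We define $U(Y)=U(Y;\mu,n)$ to be the closure of $\Bun(Y)$ in the quiver variety for $Y$. There are projective birational maps $U(X)\to U(X_j)\to U(S)$, and we denote any map to $U(S)$ by $\pi$. Dilations of $\C^2$ contract $U(S)$ to its vertex $o$. Points of $U(Y)$ are pairs $(E,\Theta)$ with $E$ a $G$-bundle. We stratify $U(Y)$ by the topological type of $E$ and the multiplicities of $\Theta$. For trivial $\Gamma$ we recover the spaces $U^d(\C^2)$ of [BFG].

As on $\C^2$, extension of the structure group extends continuously to Uhlenbeck spaces. On $S$ this follows from [BFG] by taking $\Gamma$-fixed points. On $X$, the closure of the graph lies over the graph for $S$, so it is proper over the source. It maps bijectively to the source, because the limit bundle is determined away from a finite set and the multiplicity of an ideal point is the local Chern class lost there. Such homeomorphisms do not affect any of our sheaves.

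\subsection{Local Structure}

Let $y=(E,\Theta)$ be fixed by a subtorus $T_0\subset T$. Let $Z$ consist of the support of $\Theta$ and the orbifold points. For $z\in Z$, let $\Gamma_z$ be the isotropy group and $\lambda_z$ the holonomy of $E$. Let $U_z$ be the Uhlenbeck space of $\C^2/\Gamma_z$ with holonomy $\lambda_z$ at infinity and vertex $(\text{flat bundle},\Theta_z)$.

\begin{lemma}\label{slice}
\'Etale locally and $T_0$-equivariantly,
\[
(U(Y),y)\ \simeq\ \prod_{z\in Z}(U_z,o)\times\big(H^1(\ad E(-\li)),0\big),
\]
and one side is empty only if the other is. The isomorphism preserves strata, and it lifts to an isomorphism between $U(X)$ and the corresponding spaces for the resolutions of the $\C^2/\Gamma_z$.
\end{lemma}
\begin{proof}
Put $\mathcal P=E^\rho\oplus\Theta[-1]$, and realize $G$ as the stabilizer of a tensor with closed orbit. For a family of complexes near $\mathcal P$, a $G$-structure is a tensor field of this type, defined where the complex is a bundle and extending the given field on $\li$. It is unique if it exists. By the Grothendieck--Lefschetz theorem, existence can be tested on the formal neighborhood of an ample curve which contains $\li$ and misses $Z$. There it is a system of linear equations with at most one solution. So it defines a closed substack $\mathcal M_G$ of the stack of representations. The space $U(Y)$ is the quotient of the union of those components of $\mathcal M_G$ whose generic point is a bundle with trivial holonomy.

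By formal gluing, an infinitesimal deformation of $\mathcal P$ in $\mathcal M_G$ consists of three things:
\begin{itemize}
\item a deformation of the $G$-bundle on $\overline Y\setminus Z$;
\item a deformation of $\mathcal P$, with its $G$-structure, on the formal neighborhood of $Z$;
\item an isomorphism between them on the punctured neighborhood.
\end{itemize}
By the Mayer--Vietoris sequence, the map which remembers only the second has relative tangent space $H^1(\ad E(-\li))$ and relative obstruction space $H^2(\ad E(-\li))=0$. It is therefore formally smooth.

The same argument applies to the flat bundle on $[\mathbb P^2/\Gamma_z]$, for which $H^1$ also vanishes. Hence the miniversal deformation of the vertex of the model at $z$ is a hull for the local deformation problem at $z$. It follows that the miniversal deformation of $\mathcal P$ is the product of these hulls with $H^1(\ad E(-\li))$.

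The group $T_0\times\mathrm{Aut}\,\Theta$ is reductive, so this isomorphism can be made equivariant [Ri]. It matches the components singled out above, since the conditions on them are local at $Z$. Equivariant Artin approximation [AHR] makes it \'etale local, and we take the quotient by $\mathrm{Aut}\,\Theta$. The strata are orbit types, and $U(X)$ is obtained by taking instead the quotient for a character of $\mathrm{Aut}\,\Theta$. So both are preserved.
\end{proof}

\subsection{Torus Actions and Hyperbolic Restriction}

From now on $\mu$ takes values in $T$. Let $P\supset T$ be a parabolic subgroup with Levi factor $M$. A cocharacter defining $P$ has an attracting set, with inclusion $j$ and projection $p$ to the fixed locus of the connected center of $M$. Put $\Phi_P=p_*j^!$. These functors are transitive, commute with $\pi_*$, and preserve purity [Br].

Write $K(Y)=\pi_*\IC_{U(Y)}$ and $K=K(X)$. By the decomposition theorem, each $K(Y)$ is a direct summand of $K$. For a Borel subgroup $B$ and a complex $K'$ on $U(S)$, define
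\[
\HH(K')=H^0(i_o^!\,\Phi_BK'),\qquad \HH(Y;\mu,n)=\HH(K(Y)).
\]
Let $\mathcal A\subset U(Y)$ be the closed set of points whose image in $U(S)$ is attracted to $o$. Then $\HH(K(Y))=H^0_{\mathcal A}(\IC)$.

\begin{lemma}\label{cycles}
The space $\HH(K(Y))$ has a basis given by the half-dimensional components of $\mathcal A\cap\Bun(Y)$. Any projection $K\to K(Y)$ which is the identity over $\Bun(Y)$ induces the restriction of cycles.
\end{lemma}
\begin{proof}
Combine a large multiple of the cocharacter with the inverse dilation. The image of $\mathcal A$ is still attracted to $o$, and the symplectic form now has negative weight. So the preimage of $\mathcal A$ in the smooth quiver variety is isotropic. Hence $\mathcal A$ meets each stratum of the quiver variety for $Y$ in an isotropic subvariety. The strata of $U(Y)$ are symplectic subvarieties of these strata, because the trace form is nondegenerate on $\g$. Thus $\mathcal A$ meets each of them in at most half its dimension.

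Let $\partial$ be the complement of $\Bun(Y)$. The strict costalk bounds for $\IC$ give $H^i_{\mathcal A\cap\partial}(\IC)=0$ for $i\leq0$. So $H^0_{\mathcal A}(\IC)$ embeds in the span of the components. Normalize $\IC$ to have weight $0$. Fundamental classes then have weight $0$, while $H^1_{\mathcal A\cap\partial}(\IC)$ has weights at least $1$. So the embedding is onto. The last statement follows by restricting to $\Bun(Y)$.
\end{proof}

\subsection{The Fock Space}

We recall the case of $\C^2$ from [BFN, Chapters 4--6]. The complexes $\Phi_P\IC_{U^d(\C^2)}$ are semisimple perverse sheaves. Let $F_d^M$ be the multiplicity space of the constant sheaf on the small diagonal $\C^2\subset\Sym^d\C^2$, and put $F_d=F_d^T$. Then $F_d$ has a basis of cycles labelled by the simple roots. For a standard Levi subgroup $M$, the subspace $F_d^M$ is spanned by the cycles whose labels are not roots of $M$. Transitivity gives
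\[
F_d=F_d^M\oplus F_d(M),
\]
where $F_d(M)$ is the sum of the spaces $F_d$ for the simple factors of $M$.

For a sequence $F=(F_d)$ of vector spaces, place $F_d\otimes\C_X[2]$ on the small diagonal of $\Sym^dX$. Let $\F(F)$ be the free commutative algebra on these sheaves, for the convolution $*$ given by addition of ideal points. Since $\pi_*\C_X[2]=\C_S[2]\oplus(\delta_o\otimes H_2(X))$, we have
\[
\HH(\pi_*\F(F))=\Sym\Big(\bigoplus_dF_d\otimes H_2(X)\Big).
\]

\begin{proposition}\label{fock}
On $U(X)$ we have
\[
\Phi_P\IC=\bigoplus\IC_{U_M}*\F(F^M),
\]
where the sum is over the Uhlenbeck spaces $U_M$ of $M$-bundles on $X$, of all topological types. For $M=T$ this reads $\Phi_B\IC=\bigoplus_{\gamma\in\mu}J_\gamma\otimes\F(F)$, where each $J_\gamma$ is a line.
\end{proposition}
\begin{proof}
The fixed points are the pairs $(E,\sum d_ix_i)$ with $E$ an $M$-bundle. By Lemma \ref{slice} and the case of $\C^2$, the pure complex $\Phi_P\IC$ is perverse, and its multiplicity space at such a point is $\bigotimes_iF^M_{d_i}$. The label of a cycle is determined by which central tori of larger Levi subgroups attract it to the small diagonal. So every equivariant local isomorphism preserves labels. The monodromy therefore only permutes points of equal multiplicity, and the decomposition follows.

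A $T$-bundle is a class $\gamma\in Q\otimes\mathrm{Pic}\,X=Q\otimes Q'^*$ in the coset $\mu$, and it has instanton number $(\gamma,\gamma)/2$. The line $J_\gamma$ is the hyperbolic restriction of the constant sheaf on $H^1(\ad E_\gamma(-\li))$.
\end{proof}

The sheaves $\Phi_B\IC$ for different $B$ are canonically isomorphic. Indeed, the localization theorem gives an equivariant isomorphism between them over $\C(\h)$. As the sheaves are perverse, it is triangular, and its component in $\mathrm{Ext}^0$ is an isomorphism, homogeneous of degree $0$. If $B,B'$ are separated by one wall $\alpha$, this isomorphism is induced from the parabolic that they generate. It then depends only on the variable $\alpha$, so it is constant. The construction is local. We may therefore regard $F_d$, $J_\gamma$ and $\HH$ as independent of $B$.

We call a collection of isomorphisms
\[
t_d:F_d\to\h,\qquad s_\gamma:J_\gamma\to\C
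\]
a \emph{frame}. By Proposition \ref{fock}, a frame gives a graded isomorphism $\bigoplus_n\HH(X;\mu,n)\simeq V_\mu$.

\section{Geometric Realization of the Virasoro Operators}

\subsection{The Operators $D_\alpha$}

Let $P$ have Levi factor $M_\alpha$, with roots $\pm\alpha$. By Proposition \ref{fock} and the semismallness of rank two quiver varieties, $\Phi_PK$ is a semisimple perverse sheaf. Its summands with ideal points away from the origin have $\HH=0$. The other summands are the sheaves $\IC_x$, where $x=\mathfrak M^{reg}_0(v_x,w)$ is a moduli space of rank two bundles on the orbifold $S$.

Let $D_\alpha$ be the operator on $\HH(K)$ induced by the endomorphism of $\Phi_PK$ which acts on the $\IC_x$-isotypic part by
\begin{equation}\label{D}
\frac{\dim x+2\sum_i(v_x)_i}{2(h'+2)} .
\end{equation}
This number is unchanged if the bundles are dualized or twisted by a character of $\Gamma$. It is positive unless $\IC_x=\delta_o$. The operator $D_\alpha$ preserves $\HH(K')$ for every direct summand $K'$ of $K$. We will see in Proposition \ref{typeA} that it does not depend on $P$.

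A frame is \emph{adapted} to $\alpha$ if
\[
t_d(F_d(M_\alpha))=\C\alpha,\qquad t_d(F_d^{M_\alpha})=\alpha^\perp,\qquad D_\alpha=L_0^\alpha-a_\alpha(\mu).
\]

\subsection{Groups of Type A}

Consider $GL(m)$ with holonomy $(\mu_1,\dots,\mu_m)$. Let $\widetilde K$ be the direct image, on the affine quiver varieties, of the constant perverse sheaves on the Gieseker spaces, summed over all Chern classes. Nakajima's algebra $\widehat\g'$ acts on $\widetilde K$ by morphisms of sheaves. We use two facts from [Na98], [Na09], [Na13] and [MO].

\medskip
\noindent(N1) Up to summands with ideal points away from the origin, $\widetilde K=\bigoplus_x\IC_x\otimes L(w-v_x)$. Here $x$ runs over the nonempty spaces $\mathfrak M_0^{reg}(v_x,w)$, and $L(\lambda)$ is irreducible of highest weight $\lambda$.

\noindent(N2) With the polarization given by an orientation of the quiver, $\HH(\widetilde K)=\mathsf V_1\otimes\dots\otimes\mathsf V_m$ as a $\widehat\g'$-module, where $\mathsf V_a$ is the level one module of $\mu_a$. This identification is independent of $B$ and compatible with Levi subgroups.
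\medskip

These facts are usually stated for the standard stability parameter. But $\widetilde K$ is the same for all generic parameters, being a specialization from a generic value of the complex moment map. Specializing instead from the wall of a finite simple root shows that $e_j,f_j$ remain Hecke correspondences. For our parameter they modify a sheaf along $C_j$.

\begin{lemma}\label{additive}
Let $z$ be an operator of nonzero weight, defined for all $m$ by morphisms of sheaves. If $z$ acts on $\bigotimes\mathsf V_a$ as the sum of its actions on the factors, then $z$ acts as an element of $\widehat\g'$.
\end{lemma}
\begin{proof}
Morphisms preserve isotypic components, so by (N1) $z$ commutes with the Casimir operator. Taking $m=1,2$, it commutes with the Casimir tensor $\sum u_i\otimes u^i$ of $\widehat\g'$. That is,
\[
\sum[z,u_i]\otimes u^i=-\sum u_i\otimes[z,u^i].
\]
Apply a weight zero matrix coefficient to the second factor. This shows that $[z,u]\in\widehat\g'$ for every $u$ in the Cartan subalgebra, and for a suitable $u$ this bracket is a nonzero multiple of $z$. The same identity forces the elements obtained on the two factors to agree.
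\end{proof}

\begin{proposition}\label{typeA}
(a) If the simple factors of a Levi subgroup $M\supset T$ are of type A, there is a frame adapted to every root of $M$. The operators $D_\alpha$ do not depend on $P$.

(b) For $GL(m)$, the subalgebra $\widehat{sl}_2^{\,\beta_j}$ acts by morphisms of the direct images to the Uhlenbeck spaces of $X_j$. Fix a bundle on $X_j$ and ideal points away from the orbifold point. The multiplicity spaces at these data, summed over $\Theta$ at the orbifold point, form an irreducible module with its highest weight vector at $\Theta=0$.
\end{proposition}
\begin{proof}
The direct image of the constant sheaf from the Gieseker space to the Uhlenbeck space of $X$ is $\bigoplus\IC*\F(\C)$ [Ba]. Baranovsky's operators $p_\xi(d)$, for $\xi\in H_2(X)$, act on the second factor.

The torus fixed components are products of Hilbert schemes, indexed by $(\gamma_a,n_a)_{a\leq m}$. Consider the local polarization, built from a half of $H^1(\mathrm{End}\,E_\gamma(-\li))$ and the standard polarization on $\C^2$ at each ideal point. For it, $p_\xi(d)$ is the sum of the Nakajima operators of the factors [MO, Theorem 12.2.1]. In other words, the multiplicity space of the small diagonal is $\C^m$, and $\F(\C)$ accounts for the diagonal line. By symmetry, $F_d(SL(m))$ is the subspace with sum zero.

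The polarization in (N2) contains $w_b\cdot v_a-\langle v_b,v_a\rangle$ copies of the root $\epsilon_a-\epsilon_b$, where $\langle\,,\rangle$ is the Euler form. Write $v_a=v(\gamma_a)+n_a\delta$ and $\partial_a=\langle\delta,v_a\rangle$. The two polarizations then differ by a sign depending only on $\gamma$, times
\begin{equation}\label{sign}
\prod_{a<b}(-1)^{n_a\partial_b+n_b\partial_a}=(-1)^{(\sum n_a)(\sum\partial_a)}\prod_a(-1)^{n_a\partial_a}.
\end{equation}
So $p'_\xi(d)=(-1)^{d\langle\delta,v\rangle}p_\xi(d)$ satisfies the hypothesis of Lemma \ref{additive}. It acts as $A_d\xi\otimes t^d$ for some $A_d\in GL(\h')$.

The maps $A_d$ are scalars (compare [Nag], [De]). To see this, take $m=1$ and $d<0$. Since $e_j,f_j$ modify sheaves only along $C_j$, they preserve the span of the vectors obtained from line bundles by the operators $p_{C_j}$. They also kill $p_\xi(d)1$ when $\xi\cdot C_j=0$. As they act by vertex operators, $A_d$ preserves both $\C\beta_j$ and $\beta_j^\perp$ for every $j$, so it is a scalar. The Heisenberg relations then give the case $d>0$.

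Now fix $c_1$, which fixes $\sum\partial_a$. By (\ref{sign}), the isomorphism (N2) is given by a frame, and it takes the Fock space of $\F(\C)$ to the diagonal Heisenberg algebra. For $m=2$, (N1) and (\ref{gko}) show that $L_0^\alpha$ acts on the $\IC_x$-isotypic part by a constant plus
\[
\frac{|w+\rho|^2-|w-v_x+\rho|^2}{2(h'+2)},
\]
where $\rho$ now denotes the Weyl vector of $\widehat\g'$. This is the number (\ref{D}). The constant is the eigenvalue on the Cartan component, which is the lowest one.

Since (N2) is compatible with Levi subgroups, the same holds for every root of $GL(m)$ and every choice of parabolic. The frames for different $c_1$ can be given the same $t_d$, because the sign $(-1)^{\sum n_a}$ can be moved into the $s_\gamma$ by multiplying by $(-1)^{L_0}$. Proposition \ref{fock} now gives the frame in (a). Two parabolics with Levi factor $M_\alpha$ are joined by a chain in which consecutive members lie in a common parabolic of semisimple rank two. Its Levi factor is of type A, so $D_\alpha$ is independent of $P$.

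For (b), the subalgebra is generated by $e_j,f_j$ and the $p'_{C_j}(d)$, all of which modify sheaves only along $C_j$. The local model at the orbifold point is a quiver variety for $\widehat{sl}_2$. By (N1) for that model, the multiplicity spaces have the character of the stated irreducible module. An integrable module with this character is irreducible.
\end{proof}

\subsection{General Groups}

\begin{lemma}\label{unique}
Two frames adapted to $\alpha$ differ by a composition of the following changes, each of which preserves adaptedness:
\begin{itemize}
\item multiplying $V_\mu$ by $\kappa^{\,l}$, where $\kappa\in\C^*$ and $l$ is the zero mode of $\omega_{\alpha\otimes\h'}$;
\item changing $t_d$ on $F_d^{M_\alpha}$;
\item multiplying $s$ by a function which is constant on cosets of $\alpha\otimes Q'$.
\end{itemize}
\end{lemma}
\begin{proof}
These changes commute with $L_0^\alpha$. Conversely, suppose that two adapted frames differ by a scalar $u_d$ on $F_d(M_\alpha)$. For $x=\alpha\otimes\beta$, the component of $L_0^\alpha e^\gamma$ along $e^{\gamma+x}$ is a nonzero multiple of the Schur polynomial of degree $i=-2-(x,\gamma)$ in the $x(-d)$. Every monomial of degree $i$ occurs in this polynomial, and $i$ can be arbitrarily large. So $u_d=u_1^d$, and after the first change we may assume that $u_d=1$.

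The ratio of the two functions $s$ then takes the same value at $\gamma$ and $\gamma+x$ whenever $i\geq0$. If $i<0$, apply this to the pair $(\gamma+x,-x)$, for which the degree is $-i$.
\end{proof}

\begin{proposition}\label{adapted}
There is a frame adapted to every root of $G$. The resulting isomorphism $\bigoplus_n\HH(X;\mu,n)\simeq V_\mu$ is unique up to a factor $c\kappa^n$.
\end{proposition}
\begin{proof}
Let $M_i$ and $M_{ij}$ be the Levi subgroups of one and two simple roots. They are of type A. The Dynkin diagram is a tree, so by Proposition \ref{typeA} and Lemma \ref{unique} we can choose isomorphisms $F_d(M_i)\to\C\alpha_i$ such that each adjacent pair extends to a frame adapted to $M_{ij}$. The same then holds for non-adjacent pairs, since the two factors can be rescaled separately.

Let $\varphi_i\in F_d(M_i)$ correspond to $\alpha_i$. The projection of $\varphi_j$ to $F_d(M_i)$ along $F_d^{M_i}$ is $\frac12(\alpha_i,\alpha_j)\varphi_i$. The Cartan matrix is nondegenerate, so the $\varphi_i$ form a basis of $F_d$. Define $t_d(\varphi_i)=\alpha_i$. Then $t_d(F_d^{M_i})=\alpha_i^\perp$.

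With $t$ fixed, adaptedness to $\alpha_i$ prescribes $s$ up to a constant on each coset of $\alpha_i\otimes Q'$. Equivalently, it defines an action of $\alpha_i\otimes Q'$ on the family of lines $J_\gamma$, under which $s$ must be invariant. The actions for $i$ and $j$ commute, because some $s$ is invariant under both. So they define an action of $Q\otimes Q'=\bigoplus_i\alpha_i\otimes Q'$, and we choose an invariant $s$.

We extend to all positive roots by induction on the height. Write $\alpha=\alpha'+\alpha_i$, and let $M$ be the Levi subgroup of type $A_2$ with these roots. Compare our frame with one adapted to $M$. Both send $F_d(M_{\alpha'})$, $F_d(M_i)$ and their complements to the prescribed subspaces. So the two constants $\kappa$ of Lemma \ref{unique} agree, and we may remove them. The two functions $s$ then differ by a function which is constant along both $\alpha'\otimes Q'$ and $\alpha_i\otimes Q'$. Hence our frame is adapted to $\alpha$.

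Uniqueness follows from Lemma \ref{unique} in the same way.
\end{proof}

From now on we identify $\bigoplus_n\HH(X;\mu,n)$ with $V_\mu$ by such a frame. By (\ref{sums}),
\[
D:=\frac{h'+2}{h+h'}\sum_{\alpha>0}D_\alpha=L_0^G-a(\mu).
\]

\section{The Proof of the Main Theorem}

\subsection{The Middle Intersection Cohomology}

\begin{proposition}\label{hartogs}
Let $K'$ be a direct summand of $K$, and let $P$ be a parabolic with Levi factor $M$, possibly $P=G$. Then $H^0(i_o^!\Phi_PK')$ embeds in $\HH(K')$ as the common kernel of the $D_\alpha$ for the roots $\alpha$ of $M$.
\end{proposition}
\begin{proof}
Put $\mathcal C=H_T^*(i_o^!\Phi_PK')$. Dilations contract $U(S)$ to $o$, so the costalk is pure, and $\mathcal C$ is a free $\C[\h]$-module. For $B\subset P$, the map $\mathcal C\to H_T^*(i_o^!\Phi_BK')$ is an isomorphism after localization, so it is injective. The target has no negative degrees. Therefore $H^0(i_o^!\Phi_PK')=\mathcal C^0$ embeds in $\HH(K')$.

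Let $\alpha$ be a root of $M$, and let $P_\alpha\subset P$ have Levi factor $M_\alpha$. By (\ref{D}), the kernel of $D_\alpha$ is $H^0(i_o^!\Phi_{P_\alpha}K')$. So $\mathcal C^0$ lies in every such kernel.

Conversely, let $v$ lie in all of these kernels. Each $B\subset P$ turns $v$ into a class $[v]_B\in\mathcal C\otimes\C(\h)$. Suppose that $B$ and $B'$ generate $P_\alpha$. Then $[v]_B$ and $[v]_{B'}$ both come from the same class in $H^0_T(i_o^!\Phi_{P_\alpha}K')$, so they are equal. Thus there is a single class $[v]$.

The connected stabilizer in $T$ of any point is the connected center of a Levi subgroup. By the localization theorem, $[v]$ can have poles only along root hyperplanes. For the same reason, $\mathcal C\to H_T^*(i_o^!\Phi_{P_\alpha}K')$ is an isomorphism at the generic point of the hyperplane $\alpha=0$. So $[v]$ has no pole there. Since $\mathcal C$ is free, $[v]\in\mathcal C^0$.
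\end{proof}

Take $P=G$ and $K'=K$. The contraction gives $H^0(i_o^!K)=IH_c^{mid}(U(X))$. The $D_\alpha$ are positive semidefinite, so their common kernel is $\ker D$. This proves part (i) of Theorem \ref{main}.

\subsection{The Case $\Gamma=\Z_2$}

Here $Q'=\Z\beta$, $\omega^\Gamma=\omega^\beta$ and $\mathrm{Hom}(\Gamma,T)=Q/2Q$. Call a vector of $V_Q\otimes V_Q$ \emph{reduced} if it is killed by the positive modes of the diagonal Heisenberg algebra. For any lift $\nu\in Q$ of $\mu$, the isomorphism $\sigma$ identifies $V_\mu$ with the space of reduced vectors of weight $\nu$.

By Section 2.2, $\ker L_0^\Gamma$ consists of the reduced vectors in the submodule $L(2\Lambda_0)$. Also $\omega^\alpha$ is the Sugawara vector of $\widehat{sl}_2^{\,\alpha}$ minus its Heisenberg part. So if $0\leq(\nu,\alpha)\leq2$, then
\begin{equation}\label{fe}
4D_\alpha=\sum f_\theta e_\theta
\end{equation}
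on reduced vectors, where $\theta$ runs over the positive real roots of $\widehat{sl}_2^{\,\alpha}$. In particular $D_\alpha v=0$ if and only if $v$ is a highest weight vector for $\widehat{sl}_2^{\,\alpha}$.

\begin{proposition}\label{A1}
For $\Gamma=\Z_2$ and any adapted frame, the kernel of $\HH(X;\mu,n)\to\HH(S;\mu,n)$ is $\im L_0^\Gamma$.
\end{proposition}
\begin{proof}
Choose a splitting $K=K(S)\oplus K^<$, and put
\[
W_{\mu,n}=\HH(K(S)),\qquad W'_{\mu,n}=\ker L_0^\Gamma\cap\HH(K).
\]
Both subspaces are stable under every $D_\alpha$. We show that they are equal, by induction on $n$ for all $\mu$ at once. They are equal for $(\mu,n)=(0,0)$, so we exclude that case.

We first claim that the traces of $D_\alpha$ and of $D_\alpha D_{\alpha'}$ on $W_{\mu,n}$ and on $W'_{\mu,n}$ agree. Let $M$ be the Levi subgroup whose roots are those in the span of $\alpha,\alpha'$. It is of type $A_1$, $A_1\times A_1$ or $A_2$. Decomposing $\Phi_PK(S)$ gives
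\begin{equation}\label{branch}
W_{\mu,n}=\bigoplus_x\HH(\IC_x)^{\oplus N(x)} .
\end{equation}
Here $x$ runs over the spaces of $M$-bundles on the orbifold with holonomy $\lambda$ at the origin, the remaining instanton number $k$ being concentrated there.

By Lemma \ref{slice}, $N(x)$ is the multiplicity of $\delta_o$ in $\Phi_P\IC_{U(S;\lambda,k)}$. By Proposition \ref{hartogs}, it is the dimension of the subspace of $W_{\lambda,k}$ killed by the $D_\alpha$ for all roots of $M$.

There is a parallel decomposition of $W'_{\mu,n}$. Frenkel's level-rank duality ([Fr], [Na09, Appendix]) describes the multiplicity spaces of an irreducible $\widehat{sl}_2$-module in the products $\mathsf V_1\otimes\dots\otimes\mathsf V_m$. They are the reduced weight spaces of one irreducible level two $\widehat{sl}_m$-module. By (N1) and (N2), these multiplicity spaces are the $\HH(\IC_x)$.

Let $\mathfrak m'$ be the derived algebra of $\mathrm{Lie}(M)$. As a module over the $D_\alpha$, the space $\HH(\IC_x)$ is thus a reduced weight space of an irreducible level two $\widehat{\mathfrak m}'$-module. Its highest weight reduces to $\lambda$ modulo $2Q$, since the highest weight vector corresponds to the flat bundle. Reduction modulo $2Q$ is a bijection from the level two dominant weights for $M$ in a fixed coset of its root lattice to the $M$-conjugacy classes of the possible holonomies $\lambda$.

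Restricting $L(2\Lambda_0)$ to $\widehat{\mathfrak m}'$ therefore gives a decomposition (\ref{branch}) of $W'_{\mu,n}$, with multiplicities $N'(x)$. By (\ref{fe}), $N'(x)$ is the dimension of the subspace of $W'_{\lambda,k}$ killed by the $D_\alpha$ for all roots of $M$.

If $\IC_x\neq\delta_o$, then $k<n$, and $N(x)=N'(x)$ by induction. If $\IC_x=\delta_o$, then $D_\alpha$ and $D_{\alpha'}$ vanish on $\HH(\IC_x)$. This proves the claim.

It follows that $D$ and $D^2$ have the same traces on the two spaces. On $\HH(K)$ we have $L_0^\Gamma=c-D$, where $c=n-a(\mu)$. So the eigenvalues of $D$ lie in $[0,c]$, and
\[
\mathrm{tr}\big(D(c-D)\,|\,W_{\mu,n}\big)=\mathrm{tr}\big(D(c-D)\,|\,W'_{\mu,n}\big)=0 .
\]
Hence the only possible eigenvalues of $D$ on $W_{\mu,n}$ are $0$ and $c$. The space $U(S;\mu,n)$ has no isolated point, so $H^0(i_o^!K(S))=0$. By Proposition \ref{hartogs}, the eigenvalue $0$ does not occur. Thus $W_{\mu,n}\subset W'_{\mu,n}$.

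If $W'_{\mu,n}\neq0$, then $c>0$. Otherwise, choose a shortest lift $\nu$ of $\mu$ and a chamber containing it, so that $0\leq(\nu,\alpha)\leq2$ for all $\alpha>0$. By (\ref{fe}), $W'_{\mu,n}$ would consist of highest weight vectors of $L(2\Lambda_0)$, which forces $(\mu,n)=(0,0)$. The equality of the traces of $D$ now gives $W_{\mu,n}=W'_{\mu,n}$.

Finally, the kernel of the restriction map is $\HH(K^<)$. It is a $D$-stable complement to the whole $c$-eigenspace of $D$, so it equals $\im L_0^\Gamma$.
\end{proof}

\subsection{General $\Gamma$}

\begin{proposition}\label{wall}
The kernel of $\HH(K)\to\HH(K(X_j))$ is $\im L_0^{\beta_j}$.
\end{proposition}
\begin{proof}
Write $\beta=\beta_j$. Then $H_2(X)=\C\beta\oplus H_2(X_j)$, and $H_2(X_j)=\beta^\perp$. Accordingly
\[
V_\mu=\bigoplus_{\bar\gamma}V^{loc}_{\bar\gamma}\otimes\Sym\big(\h\otimes\beta^\perp\otimes t^{-1}\C[t^{-1}]\big),
\]
where $\bar\gamma$ runs over the cosets of $Q\otimes\beta$ in $\mu$. Each $V^{loc}_{\bar\gamma}$ is an irreducible module for the lattice $Q\otimes\beta$, and $L_0^\beta$ acts on this factor.

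Geometrically, $\bar\gamma$ is a $T$-bundle on $X_j$. The direct image of $\Phi_B\IC_{U(X)}$ to $U(X_j)$ is the sum of the $V^{loc}_{\bar\gamma}$, placed at the orbifold point, convolved with $\F(F)$ on $X_j$. Apply Lemma \ref{slice} at the $T$-fixed points of $U(X_j)$. It identifies $V^{loc}_{\bar\gamma}$ with the space $\bigoplus_k\HH(T^*\mathbb P^1;\lambda,k)$ for the group $\Z_2$, where $\lambda$ is the holonomy of $\bar\gamma$ at the orbifold point.

This identification preserves cycles and their labels, so our frame restricts to a frame for $\Z_2$. The lemma also shows that the projection to $\Phi_B\IC_{U(X_j)}$ is the restriction map for $\Z_2$ on the factor $V^{loc}_{\bar\gamma}$, and the identity on $\F(F)$.

It remains to see that the restricted frame is adapted. Fix a root $\alpha$, and apply Proposition \ref{typeA}(b) with $m=2$. The decomposition by the strata $x$ of the local model is the decomposition, under $\widehat{sl}_2^{\,\beta}$, of a product of two level one modules. The component of $x$ has highest weight $w-v_x$, where $w,v_x$ are the local dimension vectors. So the local operator (\ref{D}) is the zero mode of the coset vector (\ref{gko}) for $\widehat{sl}_2^{\,\beta}$, minus its lowest eigenvalue. This is adaptedness for $\Z_2$, and Proposition \ref{A1} completes the proof.
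\end{proof}

By Lemma \ref{cycles}, the kernel of $\HH(K)\to\HH(K(Y))$ is spanned by the basis cycles which miss the open set $\Bun(Y)$. By (\ref{cap}), an irreducible cycle misses $\Bun(S)$ if and only if it misses some $\Bun(X_j)$. So the kernel for $S$ is the sum of the kernels for the $X_j$. By Proposition \ref{wall} and Lemma \ref{commute}(b), this sum is $\im L_0^\Gamma$. This proves part (ii) of Theorem \ref{main}.

\begin{corollary}\label{total}
The equivariant intersection cohomology $\bigoplus_nIH_T^*(U(S;\mu,n))$, specialized at a regular element of $\h$, is isomorphic to
\[
\big(\ker L_0^\Gamma\subset V_\mu\big)\otimes\Sym\big(\h\otimes t^{-1}\C[t^{-1}]\big).
\]
In particular $\dim IH^*(U(S;\mu,n))$ is the dimension of the degree $n$ part of this space.
\end{corollary}
\begin{proof}
By Proposition \ref{fock}, $\Phi_BK$ is $V_\mu$, placed at the origin, convolved with $\F(F)$ on $S$. By Lemma \ref{slice}, its summand $\Phi_BK(S)$ is $\bigoplus_k\HH(S;\mu,k)$ convolved with the same sheaf. Since $S$ is contractible, the cohomology of $\F(F)$ on $S$ is $\Sym(\bigoplus_dF_d)$. Now apply the localization theorem. The last statement holds because $IH^*_T$ is free, by purity.
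\end{proof}

\section{Level-Rank Duality}

\begin{proof}[Proof of Theorem \ref{duality}]
The first isomorphism is Theorem \ref{main}(ii) for the pair $(G_1,\Gamma_2)$. By Theorem \ref{main}(i), the middle intersection cohomology for $(G_2,\Gamma_1)$ is $\ker L_0^{G_2}$. The isomorphism $\sigma$ takes this kernel to $\ker L_0^{\Gamma_2}=\V(G_1,\Gamma_2)$. The middle intersection cohomology for $(G_1,\Gamma_2)$ is $\ker L_0^{G_1}$, and we saw in Section 2.2 that these two kernels are mutual commutants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dihedral}]
Here $Q'=D_k\subset\Z^k$ and $h'=2k-2$. The holonomies in the theorem are the cosets of $Q\otimes D_k$ in $Q\otimes\Z^k$. So $\sigma$ identifies $\bigoplus_\mu V_\mu$ with $V_Q^{\otimes k}$. By Theorem \ref{main}(ii), the space in the theorem is the commutant of $\omega^\Gamma$ in this algebra.

The vector $\omega^{\epsilon_a-\epsilon_b}$ is given by (\ref{gko}) for $\g$. The vector $\omega^{\epsilon_a+\epsilon_b}$ is obtained from it by applying the Chevalley involution $e^\alpha\mapsto e^{-\alpha}$ to the factor $b$. Both commute with the diagonal $\widehat{\mathfrak k}$, which therefore lies in the commutant.

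Let $\Omega^{\mathfrak k}$ be the Casimir tensor of $\mathfrak k$ for the form of $\g$. Then (\ref{sums}) gives
\[
(h+h')\,\omega^\Gamma=h'\omega-2\sum_{a<b}\Omega^{\mathfrak k}_{ab}.
\]
Using the basis $e^\alpha+e^{-\alpha}$ of $\mathfrak k$, we find $\Omega^{\mathfrak k}_{aa}=\frac12\sum_{\alpha>0}\alpha(-1)^2=h\,\omega_a$. Hence
\[
(h+h')\,\omega^G=\sum_{a,b}\Omega^{\mathfrak k}_{ab}.
\]
So the conformal vector $\omega^G$ of the commutant lies in the subalgebra generated by the diagonal $\mathfrak k$.

If $G\neq SL(2)$, then $\mathfrak k$ is semisimple, and this subalgebra is a rational affine vertex operator algebra. It has finitely many irreducible modules, and the graded pieces of the commutant are finite dimensional. So the commutant is a finite sum of irreducible modules.
\end{proof}

Two other families are worth recording. For $\Gamma=\Z_k$, the vector $\omega^\Gamma$ is the coset vector of the diagonal $\widehat\g$ in $V_Q^{\otimes k}$. Corollary \ref{total} then identifies the intersection cohomology with the weight spaces of $L(k\Lambda_0)$. This is the conjecture of [BF] for that representation, without the cohomological grading.

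For the binary icosahedral group, each $\omega^\alpha$ has central charge $1/2$, and
\[
\omega^\alpha_{(1)}\omega^{\alpha'}=\tfrac1{32}\big(\omega^\alpha+\omega^{\alpha'}-\omega^{\alpha+\alpha'}\big)\qquad\text{if }(\alpha,\alpha')=-1.
\]
So $G$-instantons on the $E_8$ singularity realize a conformal extension of the algebra generated by Ising vectors of type $3C$ which was studied in [CL]. When $G$ is also of type $E_8$, the central charge is $32$, and the algebra is isomorphic to its own commutant.

We have not treated instantons with nontrivial holonomy $\lambda:\Gamma\to G$ at the singular point. Their intersection cohomology sheaves occur among the other summands of $K$, and we expect them to give the other irreducible $\V(G,\Gamma)$-modules inside the $V_\mu$. We have also not treated nonabelian holonomy at infinity or groups which are not simply-laced. The second case would require rank two computations outside type A.

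\section{Bibliography}
\begin{description}
\item[{[AHR]}] J. Alper, J. Hall, D. Rydh, A Luna \'etale slice theorem for algebraic stacks, Ann. of Math. 191 (2020), 675--738.
\item[{[Ba]}] V. Baranovsky, Moduli of sheaves on surfaces and action of the oscillator algebra, J. Differential Geom. 55 (2000), 193--227.
\item[{[Br]}] T. Braden, Hyperbolic localization of intersection cohomology, Transform. Groups 8 (2003), 209--216.
\item[{[BF]}] A. Braverman, M. Finkelberg, Pursuing the double affine Grassmannian I, Duke Math. J. 152 (2010), 175--206.
\item[{[BFG]}] A. Braverman, M. Finkelberg, D. Gaitsgory, Uhlenbeck spaces via affine Lie algebras, Progr. Math. 244 (2006), 17--135.
\item[{[BFN]}] A. Braverman, M. Finkelberg, H. Nakajima, Instanton moduli spaces and $W$-algebras, Ast\'erisque 385 (2016).
\item[{[CL]}] H.-Y. Chen, C. H. Lam, Weyl groups and vertex operator algebras generated by Ising vectors satisfying $(2B,3C)$ condition, arXiv:1305.7307.
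\item[{[De]}] S. DeHority, Affinizations of Lorentzian Kac-Moody algebras and Hilbert schemes of points on K3 surfaces, arXiv:2007.04953.
\item[{[DL]}] C. Dong, X. Lin, Unitary vertex operator algebras, J. Algebra 397 (2014), 252--277.
\item[{[DLMN]}] C. Dong, H. Li, G. Mason, S. Norton, Associative subalgebras of the Griess algebra and related topics, in The Monster and Lie Algebras, de Gruyter, 1998.
\item[{[Fr]}] I. Frenkel, Representations of affine Lie algebras, Hecke modular forms and Korteweg-de Vries type equations, Lecture Notes in Math. 933 (1982), 71--110.
\item[{[GR]}] V. Ginzburg, S. Riche, Differential operators on $G/U$ and the affine Grassmannian, J. Inst. Math. Jussieu 14 (2015), 493--575.
\item[{[GKO]}] P. Goddard, A. Kent, D. Olive, Unitary representations of the Virasoro and super-Virasoro algebras, Comm. Math. Phys. 103 (1986), 105--119.
\item[{[JLa]}] C. Jiang, C. H. Lam, Level-rank duality for vertex operator algebras of types B and D, arXiv:1703.04889.
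\item[{[JLi]}] C. Jiang, Z. Lin, Tensor decomposition, parafermions, level-rank duality, and reciprocity law for vertex operator algebras, arXiv:1406.4191.
\item[{[KV]}] M. Kapranov, E. Vasserot, Kleinian singularities, derived categories and Hall algebras, Math. Ann. 316 (2000), 565--576.
\item[{[LY]}] C. H. Lam, H. Yamauchi, On 3-transposition groups generated by $\sigma$-involutions associated to $c=4/5$ Virasoro vectors, arXiv:1311.2829.
\item[{[Li]}] A. Licata, Framed rank $r$ torsion-free sheaves on $\C P^2$ and representations of the affine Lie algebra $\widehat{gl(r)}$, arXiv preprint, July 2006.
\item[{[MO]}] D. Maulik, A. Okounkov, Quantum groups and quantum cohomology, Ast\'erisque 408 (2019).
\item[{[Nag]}] K. Nagao, Quiver varieties and Frenkel-Kac construction, arXiv:math/0703107.
\item[{[Na94]}] H. Nakajima, Instantons on ALE spaces, quiver varieties, and Kac-Moody algebras, Duke Math. J. 76 (1994), 365--416.
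\item[{[Na98]}] H. Nakajima, Quiver varieties and Kac-Moody algebras, Duke Math. J. 91 (1998), 515--560.
\item[{[Na07]}] H. Nakajima, Sheaves on ALE spaces and quiver varieties, Mosc. Math. J. 7 (2007), 699--722.
\item[{[Na09]}] H. Nakajima, Quiver varieties and branching, SIGMA 5 (2009), 003.
\item[{[Na13]}] H. Nakajima, Quiver varieties and tensor products, II, arXiv:1207.0529.
\item[{[Na17]}] H. Nakajima, Lectures on perverse sheaves on instanton moduli spaces, arXiv:1604.06316.
\item[{[Ri]}] D. S. Rim, Equivariant $G$-structure on versal deformations, Trans. Amer. Math. Soc. 257 (1980), 217--226.
\end{description}

\end{document}
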